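\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\numberwithin{thm}{section}
\numberwithin{prop}{section}
\numberwithin{lem}{section}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\title{POISSONIAN TRIPLE CORRELATION FOR ALMOST EVERY FLAT TORUS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the triple correlation of the Laplace eigenvalues of almost every two-dimensional flat torus is Poissonian, with a power-saving error term. Aistleitner, Blomer and Radziwi\l\l{} had obtained the Poisson limit on average over the moduli space. We bound the variance of a truncated counting function by reducing it to a count of lattice points near cones of codimension two in $\R^6$.
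\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

\paragraph{\textbf{Eigenvalue statistics of flat tori}}
Up to a constant factor, the Laplace eigenvalues of a two-dimensional flat torus are the values at integer points of a form
$$
Q_u(m,n)=(1+u_1)m^2+2u_2mn+(1-u_1)n^2,\qquad u\in\R^2,\ |u|<1 .
$$
We remove the symmetry $x\mapsto -x$ and rescale to mean spacing one. Thus $0<\lambda_1\le\lambda_2\le\dots$ will denote the numbers
$$
\lambda_u(x)\coloneqq\frac{\pi\,Q_u(x)}{2\sqrt{1-|u|^2}},\qquad x\in(\Z^2\setminus\{0\})/\pm ,
$$
listed with multiplicity. ``Almost every torus'' refers to Lebesgue measure in $u$, which has the same null sets as the hyperbolic measure on the moduli space.

The conjecture of Berry and Tabor \cite{BT} predicts that for almost every torus all local correlations of $(\lambda_i)$ are those of a Poisson process. Sarnak \cite{Sar} proved this for the pair correlation. Eskin, Margulis and Mozes \cite{EMM} replaced ``almost every'' in his theorem by an explicit Diophantine condition, and Lindenstrauss, Mohammadi and Wang \cite{LMW} obtained a polynomial rate. In higher dimensions, Kim, Marklof and Welsh \cite{KMW} study the pair correlation of three-dimensional tori, and VanderKam \cite{Van} treats higher correlations when the dimension is large compared with the order.

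In dimension two, the first open case has been the \emph{triple correlation}
$$
R_3(X,f;u)\coloneqq\frac1X\sum_{\substack{i,j,l\ \text{distinct}\\ \lambda_i\le X}}f(\lambda_j-\lambda_i,\lambda_l-\lambda_i).
$$
By Weyl's law, its convergence is unaffected if $\lambda_i\le X$ is replaced by $i\le X$. The closest earlier result is the following.

\begin{thm}[\cite{ABR}]
Let $f$ be the characteristic function of a product $I_1\times I_2$ of bounded intervals. The average of the triple correlation over a box in the moduli space tends to $|I_1||I_2|$. If $I_1=I_2=I$, then for almost every $u$,
$$
\liminf_{X\to\infty}R_3(X,f;u)\le |I|^2\le\limsup_{X\to\infty}R_3(X,f;u).
$$
\end{thm}

Convergence for individual tori was left open in \cite{ABR}, where it is pointed out that an $L^2$-estimate leads to a lattice point problem in a very thin region in twelve variables. Our main result establishes this convergence, with an error term.

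\begin{thm}\label{main}
There is an absolute constant $\gamma>0$ such that, for every $f\in C_c^\infty(\R^2)$ and almost every $u$,
\begin{equation}\label{mainest}
R_3(X,f;u)=\int_{\R^2}f+O_{f,u}(X^{-\gamma}).
\end{equation}
Moreover, for almost every $u$ we have $R_3(X,f;u)\to\int f$ simultaneously for all $f\in C_c(\R^2)$ and all characteristic functions of bounded rectangles.
\end{thm}

\paragraph{\textbf{Outline of the paper}}
Put $N=X^{1/2}$. A triple $t$ of lattice vectors of size $N$ lies on a unique conic centred at the origin. It contributes to $R_3(X,f;u)$ when the shape $\tau(t)$ of this conic is within about $N^{-2}$ of $u$ (Section \ref{conics}). So we have to show that about $N^6$ points $\tau(t)$ are evenly spread over about $N^4$ cells.

In Section \ref{approx} we truncate the counting function by removing nearly parallel triples, whose first moment is small (Proposition \ref{parallel}). We then apply van der Corput's differencing before integrating over $u$. The variance is thereby controlled by the pairs $t,t+h$ that fall in the same cell and satisfy $|h|\ll H$, where $H$ is slightly larger than $N^{1/2}$ (Proposition \ref{differencing}).

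For fixed $h$, these $t$ lie near a cone of codimension two in $\R^6$. We count them by Poisson summation in Section \ref{equi}. The trivial bound for the dual sum is too large by a factor of about $H^2$, and we gain from three sources. Two curvatures of the cone save $H$ (Lemma \ref{curvature}). A slight bending of its rays saves $H^{1/2}$. Finally, few dual vectors lie close to the dual cone (Lemma \ref{dual}), which saves more than $H^{1/2}$. The resulting variance estimate (Theorem \ref{variance}) gives Theorem \ref{main} by the Borel--Cantelli lemma (Section \ref{final}).

For the differencing and stationary phase methods see \cite{GK,Hux}. Passing to dual frequencies is the standard approach to rational points near manifolds, see \cite{Hua}. The passage from a moment bound to almost sure convergence is as in \cite{Sar}.

\section{Triple correlation and conics through three points}\label{conics}

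We fix a non-negative $f\in C_c^\infty(\R^2)$ and a compact subset $\mathcal U$ of the unit disc. For large $X$ we put
$$
N=X^{1/2},\qquad L=N^{\eta},\qquad H=N^{1/2}L^{C_0}.
$$
The absolute constant $C_0$ is fixed in the proof of Theorem \ref{variance}, and $\eta>0$ is then a sufficiently small absolute constant. Constants implied by $\ll$ may depend on $f$, $\mathcal U$ and $\eta$.

We write $A\lesssim B$ if $|A|\ll L^CB$ for some $C$ depending at most on $C_0$, and $A\approx B$ if $A\lesssim B\lesssim A$. Thus $\log N\lesssim1$ and $H^2\approx N$. A function is \emph{tame} if its derivatives of order $j$ are $O_j(L^{C(j+1)})$ for all $j\geq 0$. A quantity is \emph{negligible} if it is $O_B(N^{-B})$ for every $B$.

We put $e(x)=e^{2\pi ix}$. We use integration by parts and the second derivative test in their standard forms \cite[Ch.~VIII]{Ste}. In particular, an integral of $a\,e(\Psi)$ with $a$ tame is negligible if $|\nabla\Psi|\ge L^C$ with $C$ large and the higher derivatives of $\Psi$ are at most $|\nabla\Psi|$, up to tame factors.

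\smallskip
\paragraph{\textbf{The conic of a triple}}
For $y=(y_1,y_2,y_3)\in(\R^2)^3$ let $d_1(y),d_2(y),d_3(y)$ be the three determinants $y_i\wedge y_j$. On the space of binary quadratic forms, the map $Q\mapsto(Q(y_i))_i$ has determinant a constant multiple of $d_1d_2d_3$. If this is non-zero, there is a unique form $Q_y$ with $Q_y(y_i)=1$ for $i=1,2,3$. We write $Q(\cdot,\cdot)$ for the bilinear form of $Q$.

We only consider $y$ in the set $\Omega$ where $|y|\ll1$, all $|d_i|\gg L^{-1}$, and $Q_y$ is a positive multiple of a form $Q_{\tau(y)}$ with $\tau(y)$ in a fixed compact subset of the disc. The constants here are enlarged when necessary. On $\Omega$, the functions $Q_y$ and $\tau$ are tame, and $\tau$ is a submersion with singular values $\approx1$. Moreover,
\begin{equation}\label{Ay}
\big(Q_u(y_1)-Q_u(y_3),\,Q_u(y_2)-Q_u(y_3)\big)=A_y(u-\tau(y)),
\end{equation}
where the linear map $A_y$ and its inverse are tame.

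\smallskip
\paragraph{\textbf{Frames}}
Let $J$ be the rotation by a right angle for the metric $Q=Q_y$. Let $\theta=(\theta_1,\theta_2)$ be the angles from $y_3$ to $y_1$ and to $y_2$ in this metric. Then $|\sin\theta_1|$, $|\sin\theta_2|$ and $|\sin(\theta_2-\theta_1)|$ are $\approx1$. For $h\in(\R^2)^3$ we write
$$
h_i=s_iy_i+\omega_iJy_i,\qquad s_i=s_i(y,h)=Q_y(y_i,h_i).
$$
The functions $s_i$ are linear in $h$ and homogeneous of degree $-1$ in $y$. We call $h$ \emph{tangent at $y$} if $s_1=s_2=s_3$. We then describe $h$ by the common value $s$ and by $\omega=(\omega_1,\omega_2,\omega_3)$.

For a direction $v\in(\R^2)^3$ let $q=D_vQ_y$, and put
$$
c_i(v)=q(y_i)=-2Q(y_i,v_i),\qquad \psi_i(v)=Q(Jy_i,v_i)+q(y_i,Jy_i).
$$
These are six linear coordinates on $\R^6$, with distortion $\approx1$. From $D_vs_i=Q(v_i,h_i)+q(y_i,h_i)$ we get
\begin{equation}\label{ds}
D_vs_i=\tfrac12s_i\,c_i(v)+\omega_i\,\psi_i(v).
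\end{equation}

\paragraph{\textbf{Two close triples}}
Let $|h|\ll H$. Let $Q^*$ be the form with $Q^*(y_i)+Q^*(h_i)/(4N^2)=1$ for all $i$, and put
$$
\sigma_i(y,h)=Q^*(y_i,h_i),\qquad S=(S_1,S_2)=(\sigma_1-\sigma_3,\ \sigma_2-\sigma_3).
$$
Expanding in $h/N$ gives
\begin{equation}\label{sigma}
\sigma_i=s_i+N^{-2}\sigma_i^1+|h_i|H^4N^{-4}\cdot(\text{a tame function of }y).
\end{equation}
Here $\sigma_i^1=q^1(y_i,h_i)$, and the form $q^1$ is defined by $q^1(y_i)=-Q_y(h_i)/4$. The function $\sigma^1_i$ is cubic in $h$, homogeneous of degree $-3$ in $y$, and $\lesssim|h_i||h|^2$.

For $y^\pm=y\pm h/(2N)$ we have $Q^*(y_i^\pm)=1\pm\sigma_i/N$. Write $Q^*=TQ_{u^*}$ with $T>0$, and apply \eqref{Ay} at $y^+$ and at $y^-$ with $u=u^*$. This gives
\begin{equation}\label{taudiff}
N^2\big(\tau(y^+)-\tau(y^-)\big)=-T^{-1}\big(A_{y^+}^{-1}+A_{y^-}^{-1}\big)\,NS(y,h).
\end{equation}
The matrix on the right and its inverse are tame in $y$ and $h/H$.

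\begin{lem}\label{trivial}
Suppose that $|h_1|\ge|h_2|\ge|h_3|$ and $|h_j|\asymp H_j\ge1$ for $j=1,2$. Then $y\mapsto(S_1/H_1,S_2/H_2)$ is a tame submersion with singular values $\approx1$. The set of $t\in N\Omega$ with $|S_j(t/N,h)|\le a_jH_j/N$ for $j=1,2$ has volume $\lesssim N^4a_1a_2$. It contains $\lesssim N^4(1+a_1)(1+a_2)$ points of any translate of $\Z^6$.
\end{lem}

\begin{proof}
By \eqref{ds}, the differentials $ds_i$ involve disjoint pairs of coordinates and have norms $\approx|h_i|$. With \eqref{sigma}, this proves the first claim. The volume bound follows by covering $\Omega$ with $\lesssim1$ small balls. For the last claim, apply it to the unit neighbourhood of the set.
\end{proof}

\section{Approximation of the counting function}\label{approx}

\subsection{Nearly parallel triples}
Call $t=(x_1,x_2,x_3)\in(\Z^2)^3$ \emph{admissible for $u$} if the $x_i$ are non-zero and distinct up to sign, $\lambda_u(x_1)\le X$, and $(\lambda_u(x_2)-\lambda_u(x_1),\lambda_u(x_3)-\lambda_u(x_1))\in\operatorname{supp}f$. Let $\mathcal E(u)$ be the number of admissible triples with $\min_i|d_i(t)|\le2N^2/L$.

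\begin{prop}\label{parallel}
We have $\int_{\mathcal U}\mathcal E(u)\,du\ll XL^{-1}(\log X)^4$.
\end{prop}

\begin{proof}
Consider the triples with $|x_1|\asymp M\ll N$ that are admissible for some $u\in\mathcal U$. Bounded $M$ contributes $O(1)$, so let $M$ be large. Measure lengths with $Q_u$. After permuting the $x_i$ and changing their signs, we may assume that $x_1,x_2$ is the closest pair modulo signs, and that $h=x_2-x_1$ and $h'=x_3-x_1$ realize the distances modulo signs.

Let $|h|\asymp D_1$ and $|h'|\asymp D_2$, so that $1\ll D_1\ll D_2\ll M$. The third distance is $\gg D_2$ by the triangle inequality. Since the values $Q_u(x_i)$ differ by $O(1)$, the component of $h$ along $x_1$ has length $(|h|^2+O(1))/(2|x_1|)$. The same holds for the other differences. Hence each $|x_i\wedge x_j|$ is comparable with $M$ times the corresponding distance, and
$$
|d_1d_2d_3|\gg M^3D_1D_2^2,\qquad \min_i|d_i|\asymp MD_1,\qquad |h\wedge h'|\ll D_1D_2^2/M.
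$$
The forms $Q$ with $Q(x_1)\ll M^2$ and $Q(x_j)-Q(x_1)\ll1$ fill a volume $\ll M^2/|d_1d_2d_3|$. So a given triple is admissible on a set of $u$ of measure $\ll(MD_1D_2^2)^{-1}$.

Let $g$ be the greatest common divisor of the coordinates of $h$. Given $h$, the vector $h'$ lies on $\ll1+D_1D_2^2/(gM)$ lattice lines parallel to $h$. Each of these contains $\ll gD_2/D_1$ possible points. Summing over $h$, we find $\ll D_1D_2(D_1D_2^2/M+\log M)$ pairs $(h,h')$.

There are $\ll M^2$ choices of $x_1$, so the total contribution is $\ll D_1D_2+M\log M$. For the triples counted by $\mathcal E$ we have $D_1D_2\ll MD_1\ll N^2/L$. It remains to sum over dyadic $M,D_1,D_2$.
\end{proof}

\subsection{Truncated counting function}
We choose the following smooth functions with values in $[0,1]$. The function $g$ is compactly supported in the disc and equals $1$ on $\mathcal U$. The function $\chi$ vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. The functions $w^\pm$ are tame and satisfy, on $[0,\infty)$,
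$$
1_{[0,1-1/L]}\le w^-\le1_{[0,1]}\le w^+\le1_{[0,1+1/L]}.
$$
For $w=w^\pm$ and $t\in\R^6$ put
$$
F(t;u)=g(u)\,w\Big(\frac{\lambda_u(x_1)}X\Big)\,f\big(\lambda_u(x_2)-\lambda_u(x_1),\lambda_u(x_3)-\lambda_u(x_1)\big)\prod_{i=1}^3\chi\Big(\frac{Ld_i(t)}{N^2}\Big),
$$
$$
Z_w(u)=\sum_{t\in\Z^6}F(t;u),\qquad \overline Z_w(u)=\int_{\R^6}F(t;u)\,dt.
$$
Each triple of eigenvalues corresponds to eight triples $t$. Hence, for $u\in\mathcal U$,
\begin{equation}\label{sandwich}
Z_{w^-}(u)\le8X\,R_3(X,f;u)\le Z_{w^+}(u)+\|f\|_\infty\,\mathcal E(u).
\end{equation}
In polar coordinates for $Q_u$, the measure $dx$ is $2\,d\lambda$ times the uniform probability measure on the circle. The factors $\chi$ differ from $1$ only if $\lambda_u(x_1)\le XL^{-1/2}$ or two of the directions are within $O(L^{-1/2})$ of being parallel. Therefore
\begin{equation}\label{mean}
\overline Z_w(u)=8X\int f+O(XL^{-1/2})\qquad(u\in\mathcal U).
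\end{equation}
If $F(Ny;u)\neq0$, then the values $Q_u(y_i)$ agree up to $O(N^{-2})$, so $y\in\Omega$. By \eqref{Ay},
\begin{equation}\label{F0}
F(Ny;u)=F_0\big(y,N^2(u-\tau(y))\big),
\end{equation}
where $F_0(y,\zeta)$ is tame and supported in $y\in\Omega$, $|\zeta|\lesssim1$.

\subsection{Reduction to close pairs of triples}
Fix $\phi\in C_c^\infty(\R^6)$ with $\phi\ge0$ and $\int\phi=1$, and let $\Phi(v)=\int\phi(v+v')\phi(v')\,dv'$. Let $\mu$ be the counting measure on $\Z^6$ minus Lebesgue measure, and put
$$
\mathcal P(t,t')=\Phi\Big(\frac{t-t'}H\Big)\,N^4\int F(t;u)F(t';u)\,du .
$$

\begin{prop}\label{differencing}
We have
$$
\int|Z_w-\overline Z_w|^2\,du\ll H^{-4}\iint\mathcal P(t,t')\,d\mu(t)\,d\mu(t').
$$
\end{prop}

\begin{proof}
Let $V(t_0,u)=\int\phi((t-t_0)/H)F(t;u)\,d\mu(t)$. Then $Z_w-\overline Z_w=H^{-6}\int V\,dt_0$. If $V(t_0,u)\ne0$, then $|t_0|\ll N$ and the values of $Q_u$ at the three components of $t_0$ differ by $O(NH)$. For fixed $u$, this confines $t_0$ to a set of measure $\ll N^4H^2$. By the Cauchy--Schwarz inequality,
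$$
|Z_w-\overline Z_w|^2\ll\frac{N^4}{H^{10}}\int V^2\,dt_0=\frac{N^4}{H^4}\iint\Phi\Big(\frac{t-t'}H\Big)F(t;u)F(t';u)\,d\mu(t)\,d\mu(t').
$$
Now integrate over $u$.
\end{proof}

By \eqref{F0},
\begin{equation}\label{K0}
\mathcal P(Ny,Ny')=\Phi\big(N(y-y')/H\big)\,K_0\big(y,y',N^2(\tau(y)-\tau(y'))\big),
\end{equation}
where $K_0$ is tame and its last argument is $\lesssim1$ on the support. Put $\mathcal P_h(t)=\mathcal P(t+h/2,t-h/2)$. Then \eqref{taudiff} gives
\begin{equation}\label{K}
\mathcal P_h(Ny)=K\big(y,h,NS(y,h)\big).
\end{equation}
Here $K(y,h,\zeta)$ is tame in $(y,h/H,\zeta)$ and supported in $y\in\Omega$, $|h|\ll H$, $|\zeta|\lesssim1$. From now on we only use these properties of $K$. They are preserved when the three indices are permuted.

\section{Effective equidistribution}\label{equi}

The letter $k$ will denote a vector $(k_1,k_2,k_3)$ with $k_1+k_2+k_3=0$. Thus $k\cdot\sigma=k_1S_1+k_2S_2$.

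\subsection{Curvature estimates}
Let $k\neq0$, and let $h=(s,\omega)$ be tangent at $y$ with all $h_i\ne0$. Choose an index $l$ for which $|k_l|$ is maximal. By \eqref{ds}, all three differentials $ds_i$ vanish on the plane
$$
U=\{v\in\R^6:\ c_l(v)=\psi_l(v)=0,\ \ D_vs_i=0\text{ for }i\ne l\}.
$$
Let $\sD$ be the determinant of the quadratic form $v\mapsto\frac12\sum_ik_iD_v^2s_i$ on $U$. It is taken in the basis $n_\pm$ defined in the proof below, which has distortion $\approx1$. We also put $\sE=\sum_ik_i\sigma_i^1$.

Both $\sD$ and $\sE$ depend only on $\theta,s,\omega,k$. They are homogeneous in $h$ of degrees $2$ and $3$, and in $k$ of degrees $2$ and $1$, respectively. For $0<b\le1$ let $\mathcal R_b$ be a region of the form
$$
\mathcal R_b=\{(s,\omega):\ |\omega_1|\lesssim1,\ \ |s|,|\omega_2|,|\omega_3|\lesssim b\}.
$$

\begin{lem}\label{curvature}
For $N^{-2}\le\varepsilon\le1$ we have, uniformly in $y\in\Omega$,
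$$
\int_{|k|=1}\int_{\mathcal R_b}\frac{ds\,d\omega\,dk}{|\sD|+\varepsilon}\lesssim b^2,\qquad
\int_{|k|=1}\int_{\mathcal R_b}\frac{ds\,d\omega\,dk}{|\sE|+\varepsilon}\lesssim1 .
$$
\end{lem}

\begin{proof}
Since $\varepsilon^{-\eta}\lesssim1$, it suffices to bound the integrals of $|\sD|^{-1+\eta}$ and $|\sE|^{-1+\eta}$.

Identify $(\R^2,Q_y)$ with the Euclidean plane. Relabel the indices so that $l=3$ and $|h_2|\le|h_1|$. At most one $h_i$ is not $\lesssim b$, so we still have $|s|,|\omega_2|\lesssim b$. We may take $y_i=(\cos\theta_i,\sin\theta_i)$ with $\theta_3=0$, and we put $\Delta=\theta_2-\theta_1$.

We view a quadratic form $q$ as a function of the angle on the unit circle. Then $q(y_i,Jy_i)=q'(\theta_i)/2$ and $q(Jy_i)=2A-q(\theta_i)$, where $A$ is the mean value of $q$.

\emph{Computation of $\sD$.} Write $(s,\omega_i)=|h_i|(\sin\beta_i,\cos\beta_i)$. The plane $U$ is parametrized by $(p_1,p_2)\in\R^2$ through
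$$
c_i=2p_i\cos\beta_i,\qquad\psi_i=-p_i\sin\beta_i,\qquad p_3=0.
$$
Let $Q_{y+\epsilon v}=Q+\epsilon q+\epsilon^2q_2+\cdots$, and put $c_i'=q'(\theta_i)$. Then $v_i=-\frac12c_iy_i+(\psi_i-\frac12c_i')Jy_i$. The identity $Q_{y+\epsilon v}(y_i+\epsilon v_i)=1$ gives
$$
q_2(y_i)=-Q(v_i)-2q(y_i,v_i)=\tfrac34c_i^2+\tfrac14c_i'^2-\psi_i^2 .
$$
On the circle, $\frac14q'^2=B-q^2+2Aq$ for a constant $B$. Hence $q_2=-\varrho+2Aq+BQ$, where $\varrho$ is the form with $\varrho(\theta_i)=p_i^2$.

Put $\II_i=\frac12D_v^2s_i=q(v_i,h_i)+q_2(y_i,h_i)$. Substituting the expressions above and using $\omega_i\psi_i=-sc_i/2$, we obtain
\begin{equation}\label{II}
\II_i=s\,(c_i^2-Ac_i-p_i^2)+\tfrac12|h_i|\,p_i\,c_i'\cos2\beta_i-\tfrac12\omega_i\,\varrho'(\theta_i).
\end{equation}
In particular, $\II_1$ and $\II_2$ do not depend on $\omega_3$, while
$$
\II_3=-\tfrac12\omega_3\varrho'(0)=-\frac{\omega_3\sin\theta_1\sin\theta_2}{2\sin\Delta}\Big(\frac{p_1^2}{\sin^2\theta_1}-\frac{p_2^2}{\sin^2\theta_2}\Big).
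$$
Let $n_\pm$ be the null vectors $(p_1,p_2)=(\sin\theta_1,\pm\sin\theta_2)$ of this form. In this basis,
\begin{equation}\label{D}
\sD=m_+m_--\Big(m_0-k_3\omega_3\frac{\sin\theta_1\sin\theta_2}{\sin\Delta}\Big)^2,
\end{equation}
where $m_\pm=k_1\II_1(n_\pm)+k_2\II_2(n_\pm)$ and $m_0$ do not depend on $\omega_3$.

At $n_\pm$ we have $\varrho(x)=\sin^2x$ and
$$
q(x)=2\sin x\,\big(\cos\beta_1\cos(x-\theta_1)+\alpha\sin(x-\theta_1)\big),\qquad
\alpha=\frac{\pm\cos\beta_2-\cos\beta_1\cos\Delta}{\sin\Delta}.
$$
Thus $A=\cos\beta_1\sin\theta_1+\alpha\cos\theta_1$ and $c_1'=2\cos\beta_1\cos\theta_1+2\alpha\sin\theta_1$. Now \eqref{II} factors as
$$
\II_1(n_\pm)=|h_1|\sin\theta_1\,\sin(\theta_1-2\beta_1)\,(\sin\beta_1+\alpha).
$$
With $\delta=\beta_1+\Delta$ we have $\sin\beta_1+\alpha=(\pm\cos\beta_2-\cos\delta)/\sin\Delta$. Therefore
\begin{equation}\label{T}
\mathsf T\coloneqq|\II_1(n_+)\II_1(n_-)|\approx|h_1|^2\sin^2(\theta_1-2\beta_1)\,|\sin(\delta-\beta_2)\sin(\delta+\beta_2)|.
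\end{equation}

\emph{Integration of $\sD$.} Put $a=\frac12-\eta$. Since $|k_3|\asymp1$, formula \eqref{D} gives
$$
\int_\R|\sD|^{-1+\eta}\,d\omega_3\lesssim|m_+m_-|^{-a}.
$$
The $m_\pm$ are linear forms in $k$, and $2a<1$. By the Cauchy--Schwarz inequality, the integral of $|m_+m_-|^{-a}$ over $|k|=1$ is $\ll\mathsf T^{-a}$. It remains to show that $\int\mathsf T^{-a}\,ds\,d\omega_1\,d\omega_2\lesssim b^2$. Let $C$ be a large constant.

If $|s|\ge L^{-C}|h_1|$, then $|h_1|\approx|h_2|\approx|s|$ and $d\omega_i\approx|s|\,d\beta_i$. The trigonometric factor in \eqref{T}, raised to the power $-a$, is integrable: use Cauchy--Schwarz in $\beta_2$, and then integrate over $\beta_1$. This region contributes $\lesssim\int_{|s|\lesssim b}|s|\,ds\lesssim b^2$.

If $|s|<L^{-C}|h_1|$, then $|\sin(\theta_1-2\beta_1)|\approx|\sin\delta|\approx1$, and
$$
\mathsf T\approx|h_1|^2|h_2|^{-2}\,|\omega_2^2\sin^2\delta-s^2\cos^2\delta|.
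$$
The integral of $\mathsf T^{-a}$ over $|\omega_2|\lesssim b$ is $\lesssim b\,|h_1|^{-2a}$. Integrating over $\omega_1$ and over $|s|\lesssim b$ gives $\lesssim b^2$ again.

\emph{Integration of $\sE$.} We have $\sigma_i^1=s\,q^1(\theta_i)+\frac12\omega_i(q^1)'(\theta_i)$ and $q^1(\theta_i)=-(s^2+\omega_i^2)/4$. Since $\sum k_i=0$, it follows that
$$
\sE=-\tfrac14s\sum_ik_i\omega_i^2+(\text{a term independent of }s).
$$
Integrating $|\sE|^{-1+\eta}$ over $s$ and then over $k$ leaves $\lesssim|\omega_1^2-\omega_3^2|^{-1+\eta}$. This is locally integrable.
\end{proof}

\subsection{Counting dual vectors}
Let $Y\ge1$ be at most a fixed power of $N$, and let $0<\kappa\lesssim1$. For a unit vector $z\in\Omega$ and $|k|\approx\kappa$, let $\mathcal N(z,k)$ be the number of $(h,\xi)\in\Z^6\times\Z^6$ with
$$
|h|\lesssim Y/\kappa,\qquad|\xi|\lesssim Y,\qquad|k\cdot s(z,h)-\xi\cdot z|\lesssim Y^{-9}.
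$$
Here $k\cdot s=\sum_ik_is_i$, and the implied constants are arbitrary but fixed.

\begin{lem}\label{dual}
For every measurable function $G\ge0$,
$$
\int\!\!\int_{|k|\approx\kappa}\mathcal N(z,k)\,G\big(\theta(z),k/|k|\big)\,dk\,dz\lesssim\kappa^{-4}Y^2\,\sup_\theta\int_{|k|=1}G(\theta,k)\,dk .
$$
\end{lem}

\begin{proof}
Put $\delta=Y^{-9}$. First let $\xi\neq0$, and fix $z$, $h$ and the direction of $k$. The last condition restricts $|k|$ to a set of measure $\lesssim\kappa\delta/(|\xi\cdot z|+\delta)$. This bound does not depend on the direction of $k$, so we integrate $G$ over that direction next. The integral of $\delta/(|\xi\cdot z|+\delta)$ over $z$ is $\lesssim\delta/|\xi|$. Summing over $h$ and $\xi$ gives the factor
$$
\kappa^2(Y/\kappa)^6\,\delta Y^5=\kappa^{-4}Y^2 .
$$

Now let $\xi=0$. By homogeneity we may integrate over $y\in\Omega$ in place of $z$. Write $y_i=\Gamma y_i^0$, where $y_i^0=(\cos\theta_i,\sin\theta_i)$, $\theta_3=0$ and $\det\Gamma>0$. The pair $(\Gamma^{-1},\theta)$ is a system of coordinates on $\Omega$ with Jacobian $\approx1$.

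We have $k\cdot s=\sum_ik_i\langle y_i^0,\Gamma^{-1}h_i\rangle$. This is a linear form in $\Gamma^{-1}$ with coefficient matrix $M=\sum_ik_i\,y_i^0h_i^{\mathsf t}$. So for fixed $\theta,k,h$, the condition holds on a set of $\Gamma^{-1}$ of measure $\lesssim\delta/(\|M\|+\delta)$.

Two of the $|k_i|$ are $\approx\kappa$. Fix the component of $h$ with the remaining index. Then $M$ is an affine function of the other two components, with all four singular values $\approx\kappa$. Hence
$$
\sum_h\frac{\delta}{\|M\|+\delta}\lesssim\Big(\frac Y\kappa\Big)^2\Big(1+\frac\delta\kappa\Big(\frac Y\kappa\Big)^3\Big)\lesssim\kappa^{-6}Y^2,
$$
uniformly in $\theta$ and $k$. Integrating over $k$ and $\theta$ completes the proof.
\end{proof}

\subsection{Lattice points near the cones}

\begin{prop}\label{cones}
Let $\sum'$ run over the $h\in\Z^6$ that have at least two non-zero components $h_i$. Then
$$
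{\sum_h}'\ \Big|\sum_{t\in\Z^6+h/2}\mathcal P_h(t)-\int\mathcal P_h(t)\,dt\Big|\lesssim N^{4-1/2200}H^4 .
$$
\end{prop}

\begin{proof}
We may restrict the sum to $|h_1|\ge|h_2|\ge|h_3|$ and $H_j\le|h_j|<2H_j$ for $j=1,2$, with dyadic $1\le H_2\le H_1\ll H$. Put $b=H_2/H_1$. By \eqref{K},
$$
\mathcal P_h(Ny)=\int\widehat K(y,h,k)\,e\big(Nk\cdot\sigma(y,h)\big)\,dk,
$$
where $\widehat K$ is tame and decays rapidly beyond $|k|\lesssim1$.

Let $\Lambda_0=N^{1/100}$. We split the integral smoothly into a low part $|k|\ll\kappa=\Lambda_0/H_1$ and dyadic parts $|k|\asymp\kappa$ with $\Lambda_0/H_1\le\kappa\lesssim1$. Let $\mathcal P_{h,\kappa}$ be one of these $\lesssim1$ parts, and put
$$
\Lambda=\kappa H_1\ge\Lambda_0 .
$$
Let $\Sigma$ be the sum in the statement, restricted to our range of $h$ and with $\mathcal P_{h,\kappa}$ in place of $\mathcal P_h$. By Poisson summation,
\begin{equation}\label{poisson}
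\Sigma\le\sum_h\sum_{\xi\in\Z^6\setminus\{0\}}\Big|N^6\int\mathcal P_{h,\kappa}(Ny)\,e(-N\xi\cdot y)\,dy\Big| .
\end{equation}
Whenever we discard terms by integration by parts, the bounds also decay rapidly for large $\xi$. So the discarded terms have a negligible sum.

\smallskip
\emph{Step 1: the trivial bound.} If $\kappa\lesssim1$, then $\mathcal P_{h,\kappa}\lesssim\kappa^2$, and $\mathcal P_{h,\kappa}$ is negligible unless $|S|\lesssim(\kappa N)^{-1}$. If $\kappa$ is larger, which can only happen for the low part, the same holds with $1$ in place of $\kappa$. There are $\ll H_1^2H_2^4$ vectors $h$. Lemma \ref{trivial} therefore gives
$$
\Sigma\lesssim N^4H_1H_2^3\,(1+\Lambda)(1+b\Lambda).
$$
For the low part with $H_2\le H/\Lambda_0$, this is $\lesssim N^4H^4\Lambda_0^{-1}$. For a dyadic part with $b\le\Lambda^{-11/20}$, it is $\lesssim N^4H^4\Lambda^{-1/5}$. Both bounds are acceptable.

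\smallskip
\emph{Step 2: the low part with $H_2>H/\Lambda_0$.} We split the integral in \eqref{poisson} smoothly into balls of radius $r_1=N^{-1/5}$. By Lemma \ref{trivial}, each piece is $\lesssim(Nr_1)^4\Lambda_0^2H^{-2}$.

The piece with centre $y_0$ is negligible unless $|s_j-s_3|\lesssim r_1H$ at $y_0$ for $j=1,2$. By integration by parts in $y$, it is also negligible unless
$$
|\xi-\nabla(k\cdot s)(y_0,h)|\lesssim\Lambda_0r_1\qquad\text{for some }|k|\ll\kappa .
$$
In particular $|\xi|\lesssim\Lambda_0$.

Write $\xi\cdot v=\sum_i(\xi_i'c_i(v)+\xi_i''\psi_i(v))$. Since $\xi\neq0$, there is an $i$ with $|\xi_i'|+|\xi_i''|\gtrsim1$. By \eqref{ds}, the last condition implies
$$
|\xi_i'\omega_i-\tfrac12\xi_i''s_i|\lesssim\Lambda_0r_1H .
$$
For given $y_0$ and $\xi$ we now have three independent linear conditions on $h$. They leave $\lesssim H^6r_1^3\Lambda_0$ vectors. Hence
$$
\Sigma\lesssim r_1^{-6}\cdot\Lambda_0^6\cdot H^6r_1^3\Lambda_0\cdot(Nr_1)^4\Lambda_0^2H^{-2}=N^4H^4r_1\Lambda_0^9=N^{4-11/100}H^4 .
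$$

\smallskip
\emph{Step 3: decomposition of a dyadic part with $b>\Lambda^{-11/20}$.} We have $\Lambda_0\le\Lambda\lesssim N^{1/2}$. Put
$$
Y=\Lambda^{1/11},\qquad r=\frac Y\Lambda,\qquad\varepsilon=\frac rb,\qquad P=\frac{NY^2}\Lambda,\qquad\Lambda_1=\frac{\Lambda H_1^2}N .
$$
Then $\varepsilon\le\Lambda^{-1/3}$, which is smaller than any of the fixed powers of $L^{-1}$ that occur below. We also have $\Lambda_1\lesssim\Lambda\lesssim P$ and $P\varepsilon\gtrsim Y^3$.

We use continuous smooth partitions of unity to split the integral over $(y,k)$ in \eqref{poisson} into pieces. The pieces are indexed by a unit vector $z_0\in\Omega$ and a vector $k_0$ with $|k_0|\approx\kappa$. On each of them,
$$
y=\rho z,\qquad z=z_0+rv,\qquad k=\rho^2k',\qquad k_j'=k_{0,j}+\frac Y{H_j}v_j'\quad(j=1,2),
$$
where $\rho\approx1$, $v\perp z_0$ and $|v|,|v'|\ll1$. Since $Y/H_2=\varepsilon\kappa$, the amplitude is tame in $(\rho,v,v')$. Taking out the Jacobian, we get
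\begin{equation}\label{pieces}
\Sigma\lesssim N^6\int\!\!\int_{|k_0|\approx\kappa}\sum_{h,\xi}|I|\,dk_0\,dz_0,
\end{equation}
where $I=I(z_0,k_0,h,\xi)$ is an integral over $(\rho,v,v')$ with tame amplitude.

By \eqref{sigma} and homogeneity, the phase of $I$ is
$$
\rho N\Psi+\rho^{-1}\Theta,\qquad\Psi=k'\cdot s(z,h)-\xi\cdot z,\qquad\Theta=N^{-1}k'\cdot\sigma^1(z,h).
$$
The remainder in \eqref{sigma} contributes a tame phase, which we have put into the amplitude. Neither $\Psi$ nor $\Theta$ depends on $\rho$. We have $\Theta\lesssim\Lambda_1$, and the derivatives of $\Theta$ in $(v,v')$ are $\lesssim r\Lambda_1\lesssim Y$.

The Hessian of $N\Psi$ in $(v,v')$ at the centre is $P\mathbf M$. Here $\mathbf M$ is the restriction to $z_0^\perp\times\R^2$ of the quadratic form
$$
\mathbf B(v,v')=\Lambda^{-1}\sum_ik_{0,i}D_v^2s_i+2\sum_{j=1}^2\frac{v_j'}{H_j}D_v(s_j-s_3)
$$
on $\R^6\times\R^2$, with the derivatives taken at $(z_0,h)$. Its entries are $\lesssim1$. The derivatives of $N\Psi$ of order at least three are $Pr$ times tame functions.

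Integration by parts in $(v,v')$ shows that $I$ is negligible unless the gradient of $N\Psi$ at the centre is $\lesssim P$. In that case $N\Psi$ varies by $\lesssim P$ over the piece. Integration by parts in $\rho$ then shows that $I$ is negligible unless $N\Psi\lesssim P$ at the centre. So we may assume that, at $z_0$,
\begin{equation}\label{stationary}
|s_j-s_3|\lesssim rH_j,\qquad|\xi-\nabla(k_0\cdot s)|\lesssim Y,\qquad|k_0\cdot s-\xi\cdot z_0|\lesssim Y^2/\Lambda=Y^{-9}.
\end{equation}
The radial component of the second condition follows from the other two conditions and Euler's identity.

\smallskip
\emph{Step 4: the size of one piece.} Let $h^*$ be any tangent vector at $z_0$, with non-zero components, whose coordinates $(s,\omega)$ are within $\lesssim rH_1$ of the coordinates $(s_3,\omega)$ of $h$. By \eqref{stationary}, $|h-h^*|\lesssim rH_1$. Replacing $h$ by $h^*$ therefore changes $\mathbf B$ by $\lesssim\varepsilon$. In this step, $\sD$ and $\sE$ are evaluated at $\theta(z_0)$, $h^*/H_1\in\mathcal R_b$ and $k_0/|k_0|$.

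At $h^*$, Euler's identity shows that $\mathbf B$ has the null vector given by $v=z_0$ and $v_j'=2k_{0,j}H_j/\Lambda$. So at $h^*$ the singular values of $\mathbf M$ are comparable to the seven largest singular values of $\mathbf B$.

The two covectors $d(s_j-s_3)/H_j$ have singular values $\approx1$ by \eqref{ds}, and they vanish on $U$. Let $U'$ be their span, viewed as a plane in $\R^6$. The determinant of $\mathbf B$ at $h^*$ has absolute value $\approx1$ on $U'\times\R^2$, and $\approx|\sD|$ on $(U\oplus U')\times\R^2$. Returning to $h$, we conclude that the singular values $\nu_1\ge\dots\ge\nu_7$ of $\mathbf M$ satisfy
\begin{equation}\label{nu}
\nu_1\approx\nu_4\approx1,\qquad\Pi\coloneqq(\nu_5+\varepsilon)(\nu_6+\varepsilon)\gtrsim|\sD|+\varepsilon^2 .
\end{equation}

Diagonalize $\mathbf M$. Let $\mathcal J$ be the set of $j\le6$ with $\nu_j\ge L^C\varepsilon$, where $C$ is large. It contains $1,2,3,4$. Fix the coordinates that are not in $\mathcal J$, and measure the $j$-th coordinate in units of $(P\nu_j)^{-1/2}\lesssim Y^{-3/2}$ for $j\in\mathcal J$. In these units, the Hessian of $N\Psi$ is everywhere within $o(1)$ of a fixed diagonal matrix with entries $\pm1$. The higher derivatives of $N\Psi$ and the derivatives of $\Theta$ are tame.

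Up to a negligible error, we may therefore insert a smooth cutoff to the set where the rescaled gradient of $N\Psi$ is $\lesssim1$. This cutoff does not depend on $\rho$. The rescaled gradient map is bi-Lipschitz, so the support of the cutoff has measure $\lesssim\prod_{j\in\mathcal J}(P\nu_j)^{-1/2}$ in the original coordinates.

For fixed $(v,v')$ we now integrate over $\rho$. The second derivative of the phase is $2\Theta/\rho^3$. If $|\sE|\ge L^C\varepsilon$, then $|\Theta|\gtrsim\Lambda_1|\sE|$ on the whole piece, and the second derivative test gains a factor $(\Lambda_1|\sE|)^{-1/2}$. Otherwise we estimate trivially. In both cases,
$$
|I|\lesssim\prod_{j\in\mathcal J}(P\nu_j)^{-1/2}\cdot\min\Big\{1,\Big(\frac{\varepsilon+\Lambda_1^{-1}}{|\sE|+\varepsilon}\Big)^{1/2}\Big\}.
$$
The indices $1,\dots,4$ contribute $\lesssim P^{-2}$. The indices $5$ and $6$ contribute
\begin{itemize}
\item $\lesssim P^{-1}\Pi^{-1/2}$ if both are in $\mathcal J$;
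\item $\lesssim P^{-1/2}\varepsilon/\Pi$ if only $5$ is in $\mathcal J$;
\item $1\lesssim\varepsilon^2/\Pi$ if neither is in $\mathcal J$.
\end{itemize}
By \eqref{nu}, we obtain $|I|\lesssim P^{-2}W$, where
$$
W=\frac1P\Big(\frac{\varepsilon+\Lambda_1^{-1}}{(|\sD|+\varepsilon^2)(|\sE|+\varepsilon)}\Big)^{1/2}+\frac{P^{-1/2}\varepsilon+\varepsilon^2}{|\sD|+\varepsilon^2}.
$$

\smallskip
\emph{Step 5: summation.} Fix $z_0$ and $k_0$, and divide the space of coordinates $(s_3,\omega)$ into cubes of side $rH_1=Y/\kappa$. Take two pairs $(h,\xi)$ that satisfy \eqref{stationary} and belong to the same cube. Their difference is counted by $\mathcal N(z_0,k_0)$. So each cube contains at most $\mathcal N(z_0,k_0)$ such pairs.

Averaging the bound of Step 4 over all $h^*$ in the cube gives
$$
\sum_{h,\xi}|I|\lesssim P^{-2}\,\mathcal N(z_0,k_0)\,r^{-4}\int_{\mathcal R_b}W\,ds\,d\omega .
$$
The last integral depends only on $\theta(z_0)$ and $k_0/|k_0|$. By \eqref{pieces} and Lemma \ref{dual},
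$$
\Sigma\lesssim N^6P^{-2}r^{-4}\kappa^{-4}Y^2\,\overline W=N^4H_1^4\Lambda^2Y^{-6}\,\overline W,\qquad\overline W=\sup_\theta\int_{|k|=1}\int_{\mathcal R_b}W .
$$
Lemma \ref{curvature}, the Cauchy--Schwarz inequality and $b\varepsilon=r$ give
$$
\overline W\lesssim P^{-1}\big(r^{1/2}+\Lambda_1^{-1/2}\big)+P^{-1/2}r+r^2 .
$$
Now use $\Lambda^2\lesssim N$, $(H_1/H)^4\Lambda_1^{-1/2}\lesssim\Lambda^{-1/2}$ and $\Lambda=Y^{11}$. The four terms yield
$$
\frac\Sigma{N^4H^4}\lesssim\Lambda^{1/2}Y^{-15/2}+\Lambda^{1/2}Y^{-8}+\Lambda^{1/2}Y^{-6}+Y^{-4}\ll Y^{-1/2}\le N^{-1/2200}.
$$
This completes the proof.
\end{proof}

\subsection{Variance of the truncated counting function}

\begin{thm}\label{variance}
For suitable absolute constants $C_0$ and $\eta>0$, and for $w=w^\pm$, we have
$$
\int|Z_w(u)-\overline Z_w(u)|^2\,du\ll X^2L^{-1}.
$$
\end{thm}

\begin{proof}
By Proposition \ref{differencing}, it suffices to show that $\iint\mathcal P\,d\mu\,d\mu\ll N^4H^4L^{-1}$. Put
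$$
G(t)=\int\mathcal P(t,t')\,dt',\qquad\mathcal I(h)=\int\mathcal P_h(t)\,dt .
$$
Since $\mathcal P$ is symmetric,
\begin{equation}\label{three}
\iint\mathcal P\,d\mu\,d\mu=\sum_{h\in\Z^6}\Big(\sum_{t\in\Z^6+h/2}\mathcal P_h(t)-\mathcal I(h)\Big)+\int\mathcal I\,d\mu-2\int G\,d\mu .
\end{equation}

\emph{The first term.} The vectors $h$ with at least two non-zero components are covered by Proposition \ref{cones}. The vector $h=0$ contributes $\lesssim N^6$. Suppose that only $h_1$ is non-zero. Then $\mathcal P_h$ is supported where $|\sigma_1|\lesssim1/N$, and $|\nabla\sigma_1|\approx|h_1|\ge1$ by \eqref{ds}. So both the sum over $t$ and $\mathcal I(h)$ are $\lesssim N^5$. The vectors with at most one non-zero component thus contribute $\lesssim N^5H^2$.

\emph{The second term.} We compare $\mathcal I$ on each unit cube with its value at a corner. There are $\ll H^2$ relevant cubes on which two components of $h$ are bounded. As above, they contribute $\lesssim N^5H^2$.

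On the other cubes, let $H_1\ge H_2$ be the sizes of the two largest components. Differentiate \eqref{K} with respect to $h$. By Lemma \ref{trivial}, there are tame vector fields $V_1,V_2$ on $\Omega$ with $V_jS_l=H_j\delta_{jl}$. Integrating by parts along them removes the factor $N$ that arises from the last argument of $K$. This gives
$$
|\nabla\mathcal I(h)|\lesssim\frac1{H_2}\cdot\frac{N^4}{H_1H_2}.
$$
There are $\ll H_1^2H_2^4$ such cubes for dyadic $H_1,H_2$. Together they contribute $\lesssim N^4H^3$.

\emph{The third term.} In \eqref{K0}, we integrate locally with respect to $\zeta=N^2(\tau(y)-\tau(y'))$ and four further tame coordinates of $y'$. These four coordinates range over a set of measure $\lesssim(H/N)^4$. After this change of variables, a derivative in $t$ costs a factor $\lesssim1/H$. Hence $|\nabla G|\lesssim H^3N^{-2}$, and $\int G\,d\mu\lesssim N^4H^3$.

\smallskip
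In the bounds $\lesssim N^5H^2$ above we have only used that $H/N$ is smaller than a fixed power of $L^{-1}$. So they hold with a factor $L^{C_1}$, where $C_1$ does not depend on $C_0$. Altogether, \eqref{three} is
$$
\ll N^4H^4\big(L^{C_1-2C_0}+L^CN^{-1/2200}\big).
$$
We choose $C_0$ with $2C_0\ge C_1+1$, and then $\eta$ sufficiently small.
\end{proof}

\section{Effective estimate for the triple correlation}\label{final}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f\in C_c^\infty(\R^2)$ be non-negative. Combining \eqref{sandwich}, \eqref{mean}, Proposition \ref{parallel} and Theorem \ref{variance}, we get
$$
\int_{\mathcal U}\Big|R_3(X,f;u)-\int f\Big|\,du\ll L^{-1/2}=X^{-\eta/4}.
$$
Put $\gamma=\eta/12$ and $X_n=n^{1/\gamma}$. The set of $u\in\mathcal U$ with $|R_3(X_n,f;u)-\int f|>1/n$ has measure $\ll n^{-2}$. By the Borel--Cantelli lemma, almost every $u\in\mathcal U$ lies in only finitely many of these sets.

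The function $X\mapsto XR_3(X,f;u)$ is non-decreasing, and $X_{n+1}/X_n=1+O(1/n)$. So \eqref{mainest} holds for all $X$, for almost every $u\in\mathcal U$. We exhaust the disc by compact sets. Every real $f\in C_c^\infty(\R^2)$ is a difference of two non-negative such functions, so the first assertion follows.

For the second assertion, apply the first to a countable family of test functions. We choose the family so that every real $f\in C_c(\R^2)$, and the characteristic function of every bounded rectangle, lies between two members whose integrals are arbitrarily close. Since $R_3$ is monotone in $f$, the convergence holds for all these functions outside a single null set.
\end{proof}

\end{document}
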